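\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\1}[1]{\mathbf{1}\{#1\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ZP}{\mathbb{Z}_+}
\newcommand{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\vol}{vol}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\bt}{\bar t}

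\begin{document}

\title{Cut times for lattice random walks\\ with arbitrary increments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For transient random walks on $\Z^d$, $d \geq 2$, with no assumption of symmetry, moments or regularity, we determine the degree of transience needed for the trajectory to have infinitely many cut times. If $\lambda$ is the last exit time from the origin, this event has probability one or zero according as $\sum_n \Pr(\lambda = n \mid \lambda \geq n)/\log\log n$ diverges or converges. The same test holds on $\Z$ under a regularity condition. In particular, there are symmetric, transient random walks on $\Z$ and on $\Z^2$ with only finitely many cut times. The proof rests on a precise estimate for the capacity of the range, and on a second-moment argument in which cut times are weighted according to the growth of that capacity.
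\end{abstract}

\section{Introduction}
\label{sec:intro}

A time $n$ is a \emph{cut time} of a trajectory $S = (S_0, S_1, \ldots)$ if no state visited up to time $n$ is visited after time $n$. A recurrent Markov chain has no cut times, and it is natural to ask how much transience is needed to produce infinitely many. The subject began with Erd\H os and Taylor~\cite{et}. For simple random walk on $\Z^d$, cut times have positive density when $d \geq 5$, which is when the last exit time from the origin is integrable (\emph{strong transience}). For $d \in \{3,4\}$ they have density zero, but there are still infinitely many~\cite{lawler,jp}. James and Peres~\cite{jp} proved that every transient random walk on $\Z^d$ with bounded increments has infinitely many cut times; see~\cite{blachere} for other groups. For non-homogeneous chains transience is not enough: James, Lyons and Peres~\cite{jlp} found a birth-and-death counterexample, at the critical point of Lamperti's classification~\cite{lamperti}; see also~\cite{bgs,cfr,lmw-cut}. The most general positive result that we know, due to Halberstam and Hutchcroft~\cite{hh}, covers Markov chains whose Green function decays polynomially, or slightly more slowly, along the trajectory. It includes all genuinely $d$-dimensional random walks with $d \geq 3$, but not the walks on $\Z$ and $\Z^2$ that are only just transient.

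Lo, Menshikov and Wade~\cite{lmw} measure the transience of Lamperti processes by moments of last exit times, and name cut points among their motivations. Here we show that, for every random walk in dimension at least two, the tail of the last exit time decides exactly whether there are infinitely many cut times. The threshold lies far below strong transience, since any logarithmic moment suffices. It lies strictly above transience, however, so the theorem of James and Peres does not extend to unbounded increments. As far as we know, these are the first examples of transient random walks on a group with finitely many cut times.

\section{Degree of transience}
\label{sec:degree}

We first set up the condition that appears in the main result (Section~\ref{sec:test}). Let $Z, Z_1, Z_2, \ldots$ be i.i.d.\ random variables in $\Z^d$, and let $S_n := S_0 + Z_1 + \cdots + Z_n$ for $n \in \ZP := \{0,1,2,\ldots\}$. We write $\Pr_x$ for the law with $S_0 = x$, and $\Pr := \Pr_0$. Put
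\[ S[a,b] := \{ S_n : n \in \ZP, \, a \leq n \leq b \}, \qquad A_n := S[0,n], \qquad \lambda := \sup \{ n \in \ZP : S_n = 0 \} . \]
Thus $n$ is a cut time if $A_n \cap S[n+1,\infty] = \emptyset$. Our basic assumption is the following.

\begin{description}
\item[(W)] Suppose that the support of $Z$ generates the group $\Z^d$, that $S$ is transient, and that $\Pr(\lambda > 0) > 0$.
\end{description}

Only transience is a real restriction. One can replace $\Z^d$ by the subgroup that the support generates, and if $\lambda = 0$ a.s.\ then every time is a cut time.

Let $\phi(\theta) := \Exp\, \re^{\ri \theta \cdot Z}$ and $\psi := 1 - \phi$, for $\theta$ in the torus $[-\pi,\pi]^d$. Under (W), $\psi$ vanishes only at $0$. Integrals over the torus are taken with respect to Lebesgue measure normalized to have total mass $1$, which we denote by $\vol$. For $k \in \ZP$ let $E_k := \{ \theta : |\psi(\theta)| \leq 2^{1-k} \}$, so that $E_0$ is the whole torus, and define
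\[ t_k := \int_{E_k} \Re \frac{1}{\psi}, \qquad v_k := 2^k \vol(E_k), \qquad g_k := \sum_{r \in \ZP} 2^{-|r-k|/2} v_r, \qquad \bt_k := \sum_{r \geq k} g_r . \]
Informally, $t_k$ is the expected number of returns to the origin after time $2^k$, and $g_k$ is a smoothed upper bound for the expected number between times $2^k$ and $2^{k+1}$. The next assumption is a restriction only in dimension one.

\begin{description}
\item[(R)] Suppose either that $d \geq 2$, or that $d = 1$ and there is $C < \infty$ such that $|\psi| \leq C \Re \psi$ and $v_k \leq C v_i$ for all $k \geq i \geq 0$.
\end{description}

The inequality $|\psi| \leq C \Re \psi$ holds whenever $Z$ is symmetric.

\begin{definition}
For a non-increasing sequence $b = (b_k)$ with limit $0$, set $k_j(b) := \min \{ k \geq 2 : b_k \leq 2^{-j} \}$. We say that $b$ is \emph{rapid} if $\sum_{j \geq 1} 1/\log k_j(b) = \infty$.
\end{definition}

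For example, $k^{-\alpha}$ is rapid for every $\alpha > 0$, whereas $(\log k)^{-\alpha}$ and $\exp(-\sqrt{\log k})$ are not. The following lemma, proved in Appendix~\ref{sec:appendix}, expresses our test both through the last exit time and, in the style of Chung and Fuchs, through the characteristic function.

\begin{lemma}
\label{lem:equiv}
Suppose that \textup{(W)} and \textup{(R)} hold. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=0pt]
\item The series $\displaystyle \Sigma := \sum_{n \geq 3} \frac{\Pr(\lambda = n \mid \lambda \geq n)}{\log \log n}$ diverges.
\item The sequence $\Pr(\lambda \geq 2^k)$ is rapid.
\item The sequence $t_k$ is rapid.
\item The sequence $\bt_k$ is rapid.
\end{enumerate}
If $d \geq 2$, they are also equivalent to the following.
\begin{enumerate}[label=\textup{(\roman*)},start=5]
\item The sequence $\int_{\|\theta\| \leq 2^{-k}} |1-\phi(\theta)|^{-1} \, \ud \theta$ is rapid.
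\end{enumerate}
\end{lemma}

\section{The test for cut times}
\label{sec:test}

Our main result is the following classification.

\begin{theorem}
\label{thm:main}
Suppose that \textup{(W)} and \textup{(R)} hold.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item If $\Sigma = \infty$, then $S$ has infinitely many cut times, a.s.
\item If $\Sigma < \infty$, then $S$ has finitely many cut times, a.s. Moreover, for every $a > 1$, a.s., $S[0,n] \cap S[an,\infty] \neq \emptyset$ for all sufficiently large $n$.
\end{enumerate}
\end{theorem}

Both alternatives occur among very regular walks.

\begin{corollary}
\label{cor:examples}
Let $d \in \{1,2\}$, let $\omega : [1,\infty) \to [1,\infty)$ be non-decreasing and regularly varying, and suppose that $Z$ is symmetric, with
\[ \Pr(Z = x) \asymp \|x\|^{-2d} \, (\log \|x\|)^{2-d} \, \omega(\log \|x\|), \text{ as } \|x\| \to \infty . \]
Then $S$ is transient if and only if $b_k := \sum_{i > k} (i \omega(i))^{-1}$ is finite, and in that case $S$ has a.s.\ infinitely many cut times if and only if $b$ is rapid.
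\end{corollary}

For instance, a symmetric walk on $\Z^2$ with $\Pr(Z=x) \asymp \|x\|^{-4} (\log\log \|x\|)^2$ is transient and has finitely many cut times. One with $\Pr(Z=x) \asymp \|x\|^{-4} (\log \|x\|)^\alpha$ has infinitely many, for every $\alpha > 0$.

The proof of Theorem~\ref{thm:main} is organized around the capacity of the range $A_n$, and has three parts.
\begin{itemize}
\item Theorem~\ref{thm:capacity} shows that, at time $2^k$, the reciprocal of the capacity of the range and the minimum of the Green function over the range are both within $O(g_k)$ of $t_k$.
\item In Section~\ref{sec:finite} this gives an upper bound on the chance that a gap in the self-intersections of a finite piece of the path is never closed. A counting argument then proves part~(b).
\item In Section~\ref{sec:infinite} it shows that a piece of the path of relative duration $2^{-\ell}$ carries harmonic measure $O(1/\ell)$. We deduce part~(a) from a second-moment bound, in which the factor $\log \log n$ arises as the sum of $1/\ell$ over $\ell \leq \log_2 n$.
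\end{itemize}
Section~\ref{sec:discussion} explains the connection with Lamperti processes and discusses dimension one. Appendix~\ref{sec:appendix} proves Lemma~\ref{lem:equiv} and Corollary~\ref{cor:examples}.

\begin{remarks}
\label{rems:main}
\begin{enumerate}[label=(\alph*),wide,itemsep=2pt]
\item In the terminology of~\cite{lmw}, $S$ is $\beta$-strong transient if $\Exp [\lambda^\beta] < \infty$. By Markov's inequality and Lemma~\ref{lem:equiv}(ii), the much weaker condition $\Exp [ \log^\beta (1+\lambda) ] < \infty$, for some $\beta > 0$, already implies $\Sigma = \infty$. No moment of $\log \log (3+\lambda)$ suffices. Indeed, for $\omega(k) = \exp(\sqrt{\log k})$ in Corollary~\ref{cor:examples}, all such moments are finite, by~\eqref{eq:lambda-t} below, but $b$ is not rapid.
\item Theorem~1.1 of~\cite{hh} gives infinitely many cut times if the Green function $G$ satisfies $G(S_n,S_m) = O(\Phi(n))$ a.s.\ for each $m$, where $\Phi : [0,\infty) \to (0,1]$ is a decreasing bijection with $\sum_j 1/(1 \vee \log \Phi^{-1}(\re^{-j})) = \infty$. This condition is sharp for birth-and-death chains. Theorem~\ref{thm:main} shows that, for random walks, the logarithm of time in it should be replaced by an iterated logarithm.
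\item Benjamini, Gurel-Gurevich and Schramm~\cite{bgs} proved that every transient Markov chain has an infinite \emph{expected} number of cut times. So part~(b) cannot come from a first-moment bound.
\item Several ideas below come from earlier work. The argument of Section~\ref{sec:finite} is a version of the clustering argument of~\cite{jlp}, which is related to the proof in~\cite{peres} that points of increase are rare. Hitting-probability martingales were applied to cut times in~\cite{bgs,hh}. The capacity of the range was studied by Jain and Orey~\cite{jo}. The weights in Section~\ref{sec:infinite} are in the spirit of Lawler's observation that non-intersection problems for three walks can be easier than those for two~\cite[Ch.~3]{lawler}.
\item The case $d=1$ is not settled completely. Section~\ref{sec:line} shows that the theorem becomes false if (R) is simply omitted.
\end{enumerate}
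\end{remarks}

\section{Capacity of the range}
\label{sec:capacity}

In Sections~\ref{sec:capacity}--\ref{sec:infinite} we assume (W) and (R). The letters $c$ and $C$ denote positive, finite constants that depend only on the law of $Z$ and may change from line to line. Numbered constants are fixed once chosen. Let $\cF_n := \sigma(S_0,\ldots,S_n)$.

We recall some potential theory (cf.~\cite[\S 25]{spitzer}). Let $G(x,y) := \sum_{n \in \ZP} \Pr_x(S_n = y)$. For finite, non-empty $A \subset \Z^d$, let
\[ h_A(x) := \Pr_x(S_n \notin A \text{ for all } n \geq 0), \qquad e_A(x) := \1{x \in A} \Pr_x(S_n \notin A \text{ for all } n \geq 1) . \]
A star denotes the corresponding quantity for the walk with increments $-Z$, whose Green function is the transpose of $G$. Decomposing at the last visit to $A$ gives
\begin{equation}
\label{eq:last-exit}
1 - h_A(x) = \sum_{y \in A} G(x,y) e_A(y), \qquad 1 - h^*_A(y) = \sum_{x \in A} e^*_A(x) G(x,y) .
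\end{equation}
Let $A \subseteq A'$ be finite, and evaluate each of the sums $\sum_{x,y} e^*_{A'}(x) G(x,y) e_A(y)$ and $\sum_{x,y} e^*_{A}(x) G(x,y) e_{A'}(y)$ in two ways, using~\eqref{eq:last-exit}. The case $A = A'$ shows that $e_A$ and $e^*_A$ have the same total mass, the \emph{capacity} $\capa(A)$. The general case gives
\begin{equation}
\label{eq:increment}
\capa(A') - \capa(A) = \sum_{x \in A' \setminus A} e^*_{A'}(x) h_A(x) = \sum_{x \in A' \setminus A} e_{A'}(x) h^*_A(x) .
\end{equation}
Thus capacity is monotone, and adding one point increases it by at most $1$. It is also translation invariant and subadditive. Define
\[ \rho(A) := \frac{1}{\capa(A)}, \qquad m(A) := \min_{x,y \in A} G(x,y) . \]
Both are non-increasing in $A$, and $m(A) \leq \rho(A) \leq G(0,0)$, by~\eqref{eq:last-exit}. If $\emptyset \neq B \subseteq A$ and $b \leq m(A)$, then~\eqref{eq:last-exit} with $y \in B$ gives $1 \geq b \capa(A) + (m(B) - b) e^*_A(B)$. Hence, provided $b < m(B)$,
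\begin{equation}
\label{eq:harmonic}
e^*_A(B) \leq \capa(A) \, \frac{\rho(A) - b}{m(B) - b} .
\end{equation}

We also use the killed walk that survives each step with probability $q_k := 1 - 2^{-k-1}$. We write $G_k$, $h_{A,k}$, $e_{A,k}$ and $\capa_k$ for its Green function, avoidance probabilities and capacity. The identities~\eqref{eq:last-exit} and~\eqref{eq:increment} hold for these too, and $h^*_A \leq h^*_{A,k}$.

The first lemma shows that, when $d \geq 2$, the regularity that we need is automatic.

\begin{lemma}
\label{lem:scales}
The function $1/\psi$ is integrable, and $\bt_0 < \infty$. For all $k \geq i \geq 0$,
\begin{gather}
\label{eq:g-regular}
2^{-(k-i)/2} g_i \leq g_k \leq C g_i, \qquad g_k \leq \frac{C}{k+1}, \\
\label{eq:t-g}
c \sum_{r=i}^{k-1} g_r - C g_i \leq t_i - t_k \leq \sum_{r=i}^{k-1} g_r, \qquad t_k \leq \bt_k \leq C (t_k + g_k) .
\end{gather}
\end{lemma}

\begin{proof}
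For $q \in (0,1)$ we have $\int \Re (1 - q\phi)^{-1} \leq G(0,0)$, with a non-negative integrand. Hence $t_0 < \infty$, by Fatou's lemma, and so $t_k \downarrow 0$. On $E_r \setminus E_{r+1}$ we have $|\psi| > 2^{-r}$, which gives
\begin{equation}
\label{eq:shell}
t_r - t_{r+1} \leq \int_{E_r \setminus E_{r+1}} \frac{1}{|\psi|} \leq v_r \leq g_r .
\end{equation}

Suppose that $d \geq 2$. If $|z| = 1$, then $1 - z^2 = 2(1-z) - (1-z)^2$ and $|1-z|^2 = 2 \Re (1-z)$. It follows that $|\psi(2\theta) - 2\psi(\theta)| \leq 2 \Re \psi(\theta)$. Therefore $\Re \psi(2\theta) \leq 4 \Re \psi(\theta)$, and
\begin{equation}
\label{eq:dilate}
|\psi(2\theta)| \leq 4 |\psi(\theta)|, \qquad |\psi(4\theta)| \leq 4 |\psi(\theta)| + 12 \Re \psi(\theta) .
\end{equation}
For all large $r$ we have $E_r \subset (-\pi/4,\pi/4)^d$, and there dilation by $2$ or by $4$ multiplies volume by at least $4$ or $16$, respectively. The first bound in~\eqref{eq:dilate} gives $2E_r \subseteq E_{r-2}$, so $v_r \leq v_{r-2}$ for large $r$. Since always $0 < v_{r+1} \leq 2 v_r$, we obtain
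\begin{equation}
\label{eq:v-monotone}
v_k \leq C v_i, \text{ for all } k \geq i \geq 0 .
\end{equation}
Let $U := \{ |\psi| < 3 \Re \psi \}$. The second bound in~\eqref{eq:dilate} gives $4 (E_r \setminus U) \subseteq E_{r-3}$. Hence, for all large $r$,
\begin{equation}
\label{eq:sector}
v_r \leq \tfrac{1}{2} v_{r-3} + 2^r \vol(E_r \cap U) .
\end{equation}
The function $\sum_{r=i}^{k-1} 2^r \mathbf{1}_{E_r}$ vanishes off $E_i$, and is bounded both by $2^k$ and by $4/|\psi|$. On $U$ we have $1/|\psi| \leq 3 \Re (1/\psi)$, and so
\begin{equation}
\label{eq:sector-sum}
\sum_{r=i}^{k-1} 2^r \vol(E_r \cap U) \leq v_k + C (t_i - t_k) .
\end{equation}
Sum~\eqref{eq:sector} over $i \leq r < k$, and note that $v_{i-3}$, $v_{i-2}$, $v_{i-1}$ and $v_k$ are at most $C g_i$. This gives
\begin{equation}
\label{eq:v-sum}
\sum_{r=i}^{k-1} v_r \leq C (g_i + t_i - t_k)
\end{equation}
for all large $i$, and hence for all $i$ after increasing $C$. If $d = 1$, then~\eqref{eq:v-monotone} is assumed in (R), and~\eqref{eq:sector-sum} holds with $U$ replaced by the whole torus. Thus~\eqref{eq:v-sum} holds in this case too.

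The lower bound for $g_k$ in~\eqref{eq:g-regular} follows from the definition. For the upper bound, write $g_k = \sum_{r \geq -k} 2^{-|r|/2} v_{k+r}$. By~\eqref{eq:v-monotone}, the terms with $r \geq -i$ contribute at most $C g_i$, and the others at most $C 2^{-i/2} v_0 \leq C g_i$. The definition of $g$ also gives
\[ \sum_{r=i}^{k-1} g_r \leq C \Bigl( g_i + g_k + \sum_{r=i}^{k-1} v_r \Bigr) . \]
With~\eqref{eq:v-sum} and~\eqref{eq:shell}, this proves the first statement in~\eqref{eq:t-g}, and the second follows on letting the upper index tend to infinity. In particular $\bt_0 < \infty$, so $1/\psi$ is integrable by~\eqref{eq:shell}. Finally, $(k+1) g_k \leq C \sum_{i \leq k} g_i \leq C \bt_0$.
\end{proof}

The next result says that the long-time part of the Green function is almost constant on the range.

\begin{proposition}
\label{prop:green}
There is a constant $C_0$ such that, for every $k \in \ZP$,
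\begin{align}
\label{eq:flat}
\Pr \bigl( |G(x,y) - G_k(x,y) - t_k| \leq C_0 g_k \text{ for all } x,y \in A_{2^k} \bigr) & \geq 3/4, \\
\label{eq:rho-median}
\Pr \bigl( \rho(A_{2^k}) \leq t_k + C_0 g_k \bigr) & \geq 1/2 .
\end{align}
\end{proposition}

\begin{proof}
Write $N := 2^k$, $q := q_k$ and $A := A_N$. Splitting the torus into the sets $E_r \setminus E_{r+1}$ gives
\begin{equation}
\label{eq:master}
\int \frac{1}{|\psi|} \min \bigl\{ (N|\psi|)^{1/2}, (N|\psi|)^{-1/2} \bigr\} \leq C g_k .
\end{equation}
Since $1 - q\phi = 1 - q + q\psi$ and $\Re \psi \geq 0$, we have $|1 - q\phi| \geq \frac{1}{2} \max \{ 1/N, |\psi| \}$. Fourier inversion and dominated convergence then show that
\[ G_k(0,x) = \int \frac{\re^{-\ri \theta \cdot x}}{1 - q\phi}, \qquad G(0,x) = \int \frac{\re^{-\ri \theta \cdot x}}{\psi} . \]
The function
\[ f := \frac{1}{\psi} - \frac{1}{1 - q\phi} = \frac{(1-q)\phi}{\psi (1 - q\phi)} \]
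satisfies $|f - 1/\psi| \leq 2N$ and $|f| \leq |\psi|^{-1} \min \{ 1, (N|\psi|)^{-1} \}$. Using the first bound on $E_k$ and the second off $E_k$, we get $|\int \Re f - t_k| \leq C g_k$ from~\eqref{eq:master}. Hence
\begin{equation}
\label{eq:oscillation}
|G(x,y) - G_k(x,y) - t_k| \leq C g_k + D(y-x), \text{ where } D(x) := \int |\re^{\ri \theta \cdot x} - 1| \, |f| .
\end{equation}
The function $D$ is even and subadditive. For $n \leq N$,
\[ \Exp |\re^{\ri \theta \cdot S_n} - 1| \leq (2 \Re (1 - \phi^n))^{1/2} \leq \min \{ 2, (2N|\psi|)^{1/2} \} , \]
so $\Exp D(S_n) \leq C g_k$, by~\eqref{eq:master}. With $a := 5 C g_k$, we have $\Pr(D(S_n) > a) \leq 1/5$ for all $n \leq N$. Stopping at the first time that $D(S_n) > 2a$, as in Ottaviani's inequality, gives
\[ \tfrac{4}{5} \Pr \bigl( \max_{n \leq N} D(S_n) > 2a \bigr) \leq \Pr (D(S_N) > a) \leq \tfrac{1}{5} . \]
Together with~\eqref{eq:oscillation}, this proves~\eqref{eq:flat}.

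On the event in~\eqref{eq:flat}, it follows from~\eqref{eq:last-exit} that, for every $x \in A$,
\[ 1 \leq \sum_{y \in A} G_k(x,y) e_A(y) + (t_k + C g_k) \capa(A) . \]
Multiply by $e^*_{A,k}(x)$, sum over $x$ using~\eqref{eq:last-exit} for the killed walk, and divide by $\capa(A) \capa_k(A)$. The result is
\begin{equation}
\label{eq:rho-killed}
\rho(A) \leq \frac{1}{\capa_k(A)} + t_k + C g_k .
\end{equation}

We bound $\capa_k(A)$ from below by the usual energy argument (cf.~\cite{bpp}). Fix a probability measure $\pi$ on $A$. Start an independent killed walk from $1-q$ times counting measure, and let $Y$ be the sum of the values of $\pi$ along its path. Since $(1-q) \sum_x G_k(x,y) = 1$, the integral of $Y$ is $1$, the integral of $Y^2$ is at most $2 \sum_{x,y} \pi(x) G_k(x,y) \pi(y)$, and by~\eqref{eq:last-exit} the paths that hit $A$ have mass $\capa_k(A)$. By Cauchy--Schwarz,
\[ \frac{1}{\capa_k(A)} \leq 2 \sum_{x,y} \pi(x) G_k(x,y) \pi(y) . \]
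Take $\pi$ to be the empirical measure of $S_0, \ldots, S_N$. Since $|\sum_{n=0}^N \phi^n| \leq 2 \min \{ N, 1/|\psi| \}$,
\[ \Exp \frac{1}{\capa_k(A)} \leq \frac{2}{N} \sum_{n=0}^N \Exp [ G_k(0,S_n) + G_k(S_n,0) ] \leq \frac{C}{N} \int \min \{ N, 1/|\psi| \}^2 \leq C g_k , \]
by~\eqref{eq:master}. Markov's inequality and~\eqref{eq:rho-killed} now give~\eqref{eq:rho-median}, after increasing $C_0$.
\end{proof}

Independence of increments improves such estimates. Consider a property of finite sets that is translation invariant and is inherited by subsets. Then, for $i' \leq i$,
\begin{equation}
\label{eq:hereditary}
\Pr( A_{2^i} \text{ has the property} ) \geq \tfrac{1}{2} \quad \text{implies} \quad \Pr( A_{2^{i'}} \text{ lacks the property} ) \leq 2^{i'-i} .
\end{equation}
Indeed, if the latter probability is $p$, then cutting the path into $2^{i-i'}$ equal pieces shows that $(1-p)^{2^{i-i'}} \geq 1/2$.

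\begin{theorem}
\label{thm:capacity}
For every $k \in \ZP$,
\[ \Exp \bigl[ (\rho(A_{2^k}) - t_k)^2 \bigr] + \Exp \bigl[ (m(A_{2^k}) - t_k)^2 \bigr] \leq C g_k^2 . \]
\end{theorem}

\begin{proof}
Since $m \leq \rho$, it suffices to bound the lower tail of $m$ and the upper tail of $\rho$. Killed Green functions are non-negative, so~\eqref{eq:flat} gives $m(A_{2^{k+r}}) \geq t_{k+r} - C_0 g_{k+r}$ with probability at least $3/4$. By Lemma~\ref{lem:scales}, this lower bound is at least $t_k - C(r+1) g_k$. Then~\eqref{eq:hereditary} yields
\[ \Pr \bigl( m(A_{2^k}) < t_k - C(r+1) g_k \bigr) \leq 2^{-r}, \text{ for all } r \in \ZP . \]
For $0 \leq r \leq k$, Lemma~\ref{lem:scales} gives $t_{k-r} + C_0 g_{k-r} \leq t_k + C 2^{r/2} g_k$. Cut the path into $2^r$ equal pieces and apply~\eqref{eq:rho-median} to each. Since $\rho$ is monotone,
\[ \Pr \bigl( \rho(A_{2^k}) > t_k + C 2^{r/2} g_k \bigr) \leq 2^{-2^r}, \text{ for } 0 \leq r \leq k . \]
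Moreover, $\rho(A_{2^k}) \leq G(0,0) \leq C 2^{k/2} g_k$ always. Integrating these tail bounds completes the proof.
\end{proof}

\section{Finitely many cut times}
\label{sec:finite}

We divide time into epochs over which $t_k$ halves, and bound the probability that an epoch contains a cut time.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $k_j := k_j(t)$. By Lemma~\ref{lem:equiv}, $\sum_j 1/\log k_j < \infty$. The terms are non-increasing, so $j/\log k_j \to 0$; that is, $2^j = k_j^{o(1)}$. Fix a large $j$, set $R := \lfloor k_j^{1/4} \rfloor$ and $\delta := 2^{-j}/(2R)$, and for $0 \leq r < 2R$ define
\[ y_r := 2^{-j} - r\delta, \qquad k(r) := \min \{ k : t_k \leq y_r \}, \qquad n_r := 2^{k(r)} . \]
Then $n_0 = 2^{k_j}$, $n_R = 2^{k_{j+1}}$ and $k_j \delta = k_j^{3/4 - o(1)}$. By Lemma~\ref{lem:scales}, $t_k - t_{k+1} \leq g_k \leq C/k_j$ for all $k \geq k_j - 1$. Hence, for large $j$,
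\begin{equation}
\label{eq:spacing}
y_r - \delta/2 \leq t_{k(r)} \leq y_r, \qquad k(r+1) - k(r) \geq c k_j \delta .
\end{equation}

For $p < 2R$, define the event
\[ H_p := \bigl\{ \rho(A_{n_r}) \leq y_r + \delta \text{ and } m(A_{n_r}) \geq y_r - \delta \text{ for all } r \leq p \bigr\} \in \cF_{n_p} , \]
and let $H := H_{2R-1}$. By Theorem~\ref{thm:capacity} and Chebyshev's inequality,
\begin{equation}
\label{eq:H}
\Pr(H^{\mathrm{c}}) \leq C R (k_j \delta)^{-2} \leq 1/k_j .
\end{equation}
Let $r < R$ and $r < p < 2R$, and note that $y_r \geq R\delta$. On $H_p$, \eqref{eq:last-exit} gives
\begin{equation}
\label{eq:survive}
h_{A_{n_r}}(S_{n_p}) \leq 1 - \frac{m(A_{n_p})}{\rho(A_{n_r})} \leq 1 - \frac{y_p - \delta}{y_r + \delta} \leq \frac{p - r + 2}{R} .
\end{equation}

With the convention $\min \emptyset := \infty$, define
\begin{align*}
J & := \min \{ r < R : A_{n_r} \cap S[n_{r+2},\infty] = \emptyset \}, \\
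J_p & := \min \{ r \leq p - 2 : A_{n_r} \cap S[n_{r+2}, n_p] = \emptyset \} .
\end{align*}
Suppose that $J = r \leq p - 2$. Then $S[n_p,\infty]$ avoids $A_{n_r}$, and $J_p \leq r$. In fact $J_p = r$: if $J_p = r' < r$, then both $S[n_{r'+2},n_p]$ and $S[n_p,\infty]$ would avoid $A_{n_{r'}}$, giving $J \leq r'$. Since $J_p$ is $\cF_{n_p}$-measurable, the Markov property and~\eqref{eq:survive} show that
\[ \Pr( \{J = r\} \cap H ) \leq \frac{p - r + 2}{R} \, \Pr(J_p = r), \text{ for } r < R \text{ and } r + 2 \leq p < 2R . \]
Divide by $p - r + 2$ and sum over $r$ and $p$. On the right, $\sum_r \Pr(J_p = r) \leq 1$ for each $p$. On the left, for each $r$, the difference $p - r$ takes all the values $2, \ldots, R$. Therefore
\[ \Pr( \{J < \infty\} \cap H ) \sum_{i=2}^R \frac{1}{i+2} \leq 2 . \]
With~\eqref{eq:H}, this gives $\Pr(J < \infty) \leq C/\log k_j$, which is summable in $j$.

By the Borel--Cantelli lemma, a.s., $J = \infty$ for all large $j$. Every large $n$ lies in $[n_r, n_{r+1})$ for some large $j$ and some $r < R$, and then $an \leq n_{r+2}$, by~\eqref{eq:spacing}. Since $J = \infty$, the set $S[0,n] \supseteq A_{n_r}$ meets $S[an,\infty] \supseteq S[n_{r+2},\infty]$. In particular, $n$ is not a cut time.
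\end{proof}

\section{Infinitely many cut times}
\label{sec:infinite}

Suppose now that $\Sigma = \infty$. We look for a cut time while the capacity of the range grows from $2^j$ to $2^{j+1}$. Throughout this section $j$ is sufficiently large, and constants do not depend on $j$. Set
\[ K := k_{j+j_0}(\bt), \qquad K' := k_{j+j_0+1}(\bt), \qquad L = L_j := \lceil C_1 (j + \log K') \rceil , \]
where $C_1 \geq 3$ will be chosen in Lemma~\ref{lem:tight}. By Theorem~\ref{thm:capacity}, $\Exp \rho(A_{2^K}) \leq C \bt_K \leq C 2^{-j-j_0}$. We may therefore fix the integer $j_0$ so that
\begin{equation}
\label{eq:reach}
\Pr \bigl( \capa(A_{2^K}) > 2^{j+1} \bigr) \geq 7/8 .
\end{equation}
For $k < K$ we have $2^{-j-j_0-1} \leq \bt_k - \bt_{K'} \leq C K' g_k$, by~\eqref{eq:g-regular}, and so
\begin{equation}
\label{eq:g-lower}
g_k \geq c 2^{-j}/K', \text{ for all } k < K .
\end{equation}
The sequence $L_j$ is non-decreasing. By Lemma~\ref{lem:equiv}(iv) and the elementary Lemma~\ref{lem:series}(a),
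\begin{equation}
\label{eq:L-sum}
\sum_{j \text{ even}} 1/L_j = \infty .
\end{equation}

For a constant $c_1 > 0$, call a finite set $B$ \emph{$(k,\ell)$-tight} if
\[ G(x,y) \geq t_k + c_1 \ell g_k \ \text{ and } \ G_k(x,y) \geq c_1 \ell g_k, \text{ for all } x, y \in B . \]
A short piece of the path may contain a long jump, and so need not be tight. The next lemma shows that it is nevertheless a union of boundedly many tight sets.

\begin{lemma}
\label{lem:tight}
One can choose $c_1$ and $C_1$ so that the following has probability at least $7/8$. Whenever $L \leq \ell \leq k < K$ and $0 \leq a \leq b \leq 2^{k+1}$ are integers with $b - a \leq 2^{k-\ell}$, the set $S[a,b]$ is a union of at most six $(k,\ell)$-tight sets.
\end{lemma}

\begin{proof}
Fix $L \leq \ell \leq k < K$, and for $i < k$ put $\Gamma_i := \sum_{r=i}^{k-1} g_r$. By Lemma~\ref{lem:scales},
\[ t_i - t_k - C_0 (g_i + g_k) \geq c \Gamma_i - C g_i, \qquad \Gamma_i \geq c (k-i) g_k . \]
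Hence there are constants $c_1 > 0$ and $\varepsilon \in (0,1)$, not depending on $C_1$, such that
\begin{equation}
\label{eq:good-i}
t_i - t_k - C_0 (g_i + g_k) \geq c_1 \ell g_k
\end{equation}
whenever $i \leq k - \ell/4$ and $g_i \leq \varepsilon \Gamma_i$. We claim that some integer $i \in [k - \ell/2, k - \ell/4]$ has $g_i \leq \varepsilon \Gamma_i$. If not, then $\Gamma_{i+1} \leq (1-\varepsilon) \Gamma_i$ for all such $i$, and so $g_{k-1} \leq (1-\varepsilon)^{\ell/4 - 1} \bt_0$. Since $\ell \geq L$, this contradicts~\eqref{eq:g-lower} if $C_1$ is large enough. Fix such a $C_1$ and such an $i$.

Apply~\eqref{eq:flat} at the two scales $i$ and $k$. With probability at least $1/2$, on $A_{2^i} \times A_{2^i}$ we have both $G \geq t_i - C_0 g_i$ and $G_k \geq G - t_k - C_0 g_k$. In that case $A_{2^i}$ is $(k,\ell)$-tight, by~\eqref{eq:good-i}. In particular, singletons are tight. Moreover, by~\eqref{eq:hereditary}, with $N := 2^{k-\ell+1}$,
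\[ \Pr( A_N \text{ is not tight} ) \leq 2^{1-\ell/2} . \]

Let $\sigma_0 := 0$ and $\sigma_{r+1} := \inf \{ n > \sigma_r : S[\sigma_r,n] \text{ is not tight} \}$. Each set $S[\sigma_r, \sigma_{r+1}-1]$ is tight, and the strong Markov property gives $\Pr(\sigma_6 \leq N) \leq 2^{6-3\ell}$. Thus $A_N$ is a union of at most six tight sets, except with probability at most $2^{6-3\ell}$. Every interval $[a,b]$ as in the statement lies in one of the $2^{\ell+1}$ intervals $[uN/2, uN/2 + N]$ with $0 \leq u < 2^{\ell+1}$. The total probability of failure is therefore at most $K \sum_{\ell \geq L} 2^{7-2\ell}$, which tends to $0$ as $j \to \infty$.
\end{proof}

Say that a time $n$ has \emph{scale} $k$ if $2^k < n \leq 2^{k+1}$. A time $n$ of scale $k < K$ is \emph{$j$-good}, or simply \emph{good}, if the following three conditions hold.
\begin{enumerate}[label=(G\arabic*),itemsep=0pt]
\item $2^j \leq \capa(A_{n-1})$ and $\capa(A_n) \leq 2^{j+1}$.
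\item $\rho(A_n) - \min \{ m(A_n), t_k \} \leq C_2 g_k$.
\item Whenever $L \leq \ell \leq k$ and $0 \leq a \leq b \leq n$ are integers with $b - a \leq 2^{k-\ell}$, the set $S[a,b]$ is a union of at most six $(k,\ell)$-tight sets.
\end{enumerate}
Here $C_2$ is a constant to be chosen. The event that $n$ is good belongs to $\cF_n$. Define
\[ w_n := h^*_{A_{n-1}}(S_n) \1{n \text{ is good}}, \qquad Y_j := \sum_n w_n \1{n \text{ is a cut time}} . \]
Given $\cF_n$, the probability that $n$ is a cut time is $e_n := e_{A_n}(S_n)$. The weights are chosen so that, by~\eqref{eq:increment},
\begin{equation}
\label{eq:weights}
a_n := w_n e_n = \bigl( \capa(A_n) - \capa(A_{n-1}) \bigr) \1{n \text{ is good}} .
\end{equation}
In particular $\Exp Y_j = \Exp \sum_n a_n$, and $\sum_n a_n \leq 2^j$ by (G1).

\begin{lemma}
\label{lem:first}
One can choose $C_2$ so that $\Exp Y_j \geq 2^{j-2}$.
\end{lemma}

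\begin{proof}
Put $y := 2^{-j}$ and
\[ \kappa_k := \bigl( \min \{ \rho(A_{2^k}), y \} - \min \{ m(A_{2^{k+1}}), t_k \} \bigr)^+ . \]
We have three bounds for $\kappa_k$. First, $\kappa_k \leq y$. Second, $\Exp [\kappa_k^2] \leq C g_k^2$, by Theorem~\ref{thm:capacity} at scales $k$ and $k+1$ together with Lemma~\ref{lem:scales}. Third, if $t_k \geq 2y$, then $\kappa_k > 0$ requires $m(A_{2^{k+1}}) < t_k/2$, and so $\Exp [\kappa_k^2] \leq C y^2 g_k^2 / t_k^2$ by Chebyshev's inequality. Combining these and using~\eqref{eq:t-g},
\[ \Exp [\kappa_k^2] \leq \frac{C y^2 g_k^2}{\max \{ y, g_k, t_k \}^2} \leq \frac{C y^2 g_k^2}{(y + \bt_k)^2} . \]
Let $W := \sum_k \kappa_k \1{\kappa_k > C_2 g_k}$. Since $g_k = \bt_k - \bt_{k+1}$,
\[ \Exp W \leq \sum_k \frac{\Exp [\kappa_k^2]}{C_2 g_k} \leq \frac{C y^2}{C_2} \int_0^\infty \frac{\ud x}{(y+x)^2} = \frac{C y}{C_2} . \]
Fix $C_2$ so that $\Pr(W \leq y/16) \geq 7/8$.

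With probability at least $1/2$, we have $W \leq y/16$ and the events in~\eqref{eq:reach} and Lemma~\ref{lem:tight} both occur. Suppose that this is so. The times satisfying (G1) then have scale less than $K$ and satisfy (G3). Their capacity increments sum to at least $2^j - 2$, because each increment is at most $1$.

Consider the times $n$ of scale $k$ that satisfy (G1). For these times the left side of (G2) is at most $\kappa_k$, and the differences $\rho(A_{n-1}) - \rho(A_n)$ sum to at most $\kappa_k$. Also, by (G1),
\[ \capa(A_n) - \capa(A_{n-1}) \leq 4^{j+1} \bigl( \rho(A_{n-1}) - \rho(A_n) \bigr) . \]
Hence the times that satisfy (G1) but not (G2) have total capacity increment at most $4^{j+1} W \leq 2^{j-2}$. It follows that $\sum_n a_n \geq 2^{j-1}$ with probability at least $1/2$.
\end{proof}

The next lemma is the main estimate of this section.

\begin{lemma}
\label{lem:second}
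We have $\Exp [Y_j^2] \leq C L_j 4^j$, and $\Exp [Y_j Y_{j'}] \leq 2^{j+j'+1}$ for all $j' \geq j+2$.
\end{lemma}

\begin{proof}
With the conventions $\inf \emptyset := \infty$ and $\sup \emptyset := 0$, define
\[ \tau_n := \inf \{ u > n : S_u \in A_n \}, \qquad \eta_n := \sup_{n < u < \tau_n} h_{A_n}(S_u) . \]
Given $\cF_n$, the process $h_{A_n}(S_{u \wedge \tau_n})$, $u \geq n+1$, is a non-negative martingale with mean $e_n$. Hence
\begin{equation}
\label{eq:maximal}
\Pr( \eta_n \geq x \mid \cF_n ) \leq e_n / x, \text{ for all } x > 0 .
\end{equation}
Also, by~\eqref{eq:increment}, whenever $n < n' < \tau_n$,
\begin{equation}
\label{eq:growth}
\capa(A_{n'}) - \capa(A_n) \leq \eta_n \, e^*_{A_{n'}}(S[n,n']) \leq \eta_n \capa(A_{n'}) .
\end{equation}
Two times $n < n'$ are both cut times if and only if $n' < \tau_n$ and $n'$ is a cut time. Conditioning on $\cF_{n'}$, and using $w_n \leq 1$ for the diagonal terms, we get
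\begin{equation}
\label{eq:expand}
\Exp [Y_j^2] \leq 2^j + 2 \, \Exp \sum_n w_n F_n, \text{ where } F_n := \sum_{n < n' < \tau_n} a_{n'} .
\end{equation}

Fix $n$ of scale $k < K$. If $F_n > 0$, let $n'$ be the last good time in $(n,\tau_n)$, and let $k' \geq k$ be its scale. By~\eqref{eq:weights}, $F_n$ is at most the left side of~\eqref{eq:growth}, and so $F_n \leq 2^{j+1} \eta_n$.

Suppose in addition that $\tau_n - n \leq 2^{k-\ell}$ for an integer $\ell \geq L$; this forces $\ell \leq k$. By (G3) at time $n'$, the set $S[n,n']$ is a union of at most six $(k',\ell)$-tight sets. Apply~\eqref{eq:harmonic} to each of them, with $A = A_{n'}$ and $b = \min \{ m(A_{n'}), t_{k'} \}$. By (G1) and (G2) at time $n'$,
\[ e^*_{A_{n'}}(S[n,n']) \leq 6 \cdot 2^{j+1} \frac{C_2 g_{k'}}{c_1 \ell g_{k'}} . \]
Thus, for every $\ell \geq L$,
\begin{equation}
\label{eq:F-bound}
F_n \leq C 2^j \eta_n \Bigl( \frac{\1{\ell \leq k}}{\ell} + \1{\tau_n - n > 2^{k-\ell}} \Bigr) .
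\end{equation}

To deal with the last term, let $\tilde e_n := e_{A_n,k}(S_n) = \Exp [ 1 - q_k^{\tau_n - n} \mid \cF_n ]$. If $\tau_n - n > 2^{k-\ell}$, then $1 - q_k^{\tau_n - n} \geq 1 - \exp(-2^{-\ell-1}) \geq 2^{-\ell-2}$. Hence
\begin{equation}
\label{eq:long}
\Pr( \tau_n - n > 2^{k-\ell} \mid \cF_n ) \leq 2^{\ell+2} \tilde e_n .
\end{equation}
Now split according to the $\ell \in \ZP$ for which $4^{-\ell-1} < \eta_n \leq 4^{-\ell}$. By~\eqref{eq:maximal}, each of these events contributes at most $4 e_n$ to $\Exp [\eta_n \mid \cF_n]$. Use $F_n \leq 2^{j+1} \eta_n$ when $\ell < 2L$, and use~\eqref{eq:F-bound} and~\eqref{eq:long} when $\ell \geq 2L$. Since $\log K \leq L$, we obtain
\begin{equation}
\label{eq:F-mean}
\Exp [F_n \mid \cF_n] \leq C 2^j \Bigl( L e_n + \sum_{\ell=1}^{k} \frac{e_n}{\ell} + \sum_{\ell \geq 2L} 2^{-\ell} \tilde e_n \Bigr) \leq C 2^j \bigl( L e_n + 4^{-L} \tilde e_n \bigr) .
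\end{equation}

We claim that $\sum_n w_n \tilde e_n \leq C 4^L$. For $n$ of scale $k$, the killed version of~\eqref{eq:increment} and the inequality $h^*_A \leq h^*_{A,k}$ give $w_n \tilde e_n \leq \capa_k(A_n) - \capa_k(A_{n-1})$. So the times of scale $k$ contribute at most $\capa_k(A_{n^*})$, where $n^*$ is the last good time of that scale, if there is one. If $k < L$, this is at most $|A_{n^*}| \leq 2^L + 1$. If $k \geq L$, then (G3) with $\ell = L$ covers $A_{n^*}$ by at most $6 \cdot 2^{L+1}$ sets that are $(k,L)$-tight. Each of them has killed capacity at most $1/(c_1 L g_k)$, by~\eqref{eq:last-exit}. In both cases, \eqref{eq:g-lower} shows that the contribution is at most $C 2^{L+j} K'$. Summing over $k < K$ gives at most $C 2^{L+j} (K')^2 \leq C 4^L$, since $C_1 \geq 3$. This proves the claim.

Substituting~\eqref{eq:F-mean} into~\eqref{eq:expand}, and using the claim and $\sum_n w_n e_n \leq 2^j$, gives $\Exp [Y_j^2] \leq C L 4^j$.

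Finally, let $j' \geq j + 2$. If $n$ is $j$-good and $n'$ is $j'$-good, then $n < n'$ and $\capa(A_{n'}) \geq 2 \capa(A_n)$. If also $n' < \tau_n$, then $\eta_n \geq 1/2$, by~\eqref{eq:growth}. The capacity increments at $j'$-good times sum to at most $2^{j'}$. Conditioning as for~\eqref{eq:expand} and applying~\eqref{eq:maximal}, we get
\[ \Exp [Y_j Y_{j'}] \leq 2^{j'} \, \Exp \sum_n w_n \1{\eta_n \geq 1/2} \leq 2^{j'+1} \, \Exp \sum_n w_n e_n \leq 2^{j+j'+1} . \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Fix a large $j_1$. By~\eqref{eq:L-sum}, there is a finite set $I$ of even integers $j \geq j_1$ with $s := \sum_{j \in I} 1/L_j \geq 1$. Let $Y := \sum_{j \in I} Y_j/(2^j L_j)$. Lemmas~\ref{lem:first} and~\ref{lem:second} give
\[ \Exp Y \geq s/4, \qquad \Exp [Y^2] \leq C s + 2 s^2 . \]
By Cauchy--Schwarz, $\Pr(Y > 0) \geq c$, where $c$ does not depend on $j_1$. If $Y > 0$, then there is a cut time $n$ with $n \geq \capa(A_{n-1}) \geq 2^{j_1}$. Letting $j_1 \to \infty$, we see that there are infinitely many cut times with probability at least $c$.

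A time $n > \lambda$ is a cut time of $S$ if and only if $n-1$ is a cut time of $(S_{u+1} - S_1; u \in \ZP)$. Since $\lambda < \infty$ a.s., the event that there are infinitely many cut times is a.s.\ invariant under the shift of the i.i.d.\ sequence $(Z_u)$. By ergodicity its probability is $0$ or $1$, and so it is $1$.
\end{proof}

\section{Discussion}
\label{sec:discussion}

\subsection{Lamperti processes}
\label{sec:lamperti}

The following heuristic, which is not used in the proofs, explains how a homogeneous walk can imitate the non-homogeneous example of~\cite{jlp}. Take a walk as in Corollary~\ref{cor:examples}, and observe $\log \|S_n\|$ only when it has changed by an amount of order one. The resulting process resembles a birth-and-death chain in which the edge from $k$ to $k+1$ has resistance $r_k = 1/(k \omega(k))$. For $\omega(k) = k^\alpha$, this chain has increments with second moment $s^2 = 1$ and mean asymptotic to $c/k$, where $2c = 1 + \alpha$. It is thus a Lamperti process of the type studied in~\cite{lmw}, and slowly varying $\omega$ corresponds to the critical case $2c = s^2$.

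The example of~\cite{jlp} has $r_k \asymp k^{-1} (\log k)^{-\beta}$ with $\beta > 1$. Under regularity conditions, Cs\'aki, F\"oldes and R\'ev\'esz~\cite{cfr} showed that a birth-and-death chain has infinitely many cut points precisely when
\[ \sum_{k \geq 2} \frac{r_k}{(r_k + r_{k+1} + \cdots) \log k} = \infty . \]
Putting $k = \log n$ turns this series into $\Sigma$. In this picture, Section~\ref{sec:infinite} shows that passing from cut points of the chain of scales to cut times of the walk itself does not alter the test.

\subsection{Random walks on the line}
\label{sec:line}

In dimension one, the divergence of $\Sigma$ is not always necessary. Suppose that $Z \leq 1$ a.s.\ and $\Exp Z > 0$. Then $p := \Pr( S_n > 0 \text{ for all } n \geq 1 ) > 0$. By time reversal and independence, for each $n$ the walk is below $S_n$ before time $n$ and above $S_n$ afterwards with probability at least $p^2$. By the zero--one law just used, there are a.s.\ infinitely many cut times.

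On the other hand, if $Z_u \leq -u$ for some $u \geq n$, then $S_u < 0$ and the walk must later pass through $0$, so $\lambda \geq n$. The choice $\Pr(Z \leq -u) \asymp (u \log u)^{-1} (\log \log u)^{-2}$ is compatible with $\Exp Z > 0$, and gives $\Pr(\lambda \geq 2^k) \geq c/\log k$ for large $k$. This sequence is not rapid. Hence $\Sigma < \infty$, since the equivalence of (i) and (ii) in Lemma~\ref{lem:equiv} does not use (R). We leave the following open.

\begin{problem}
Does $\Sigma = \infty$ imply infinitely many cut times for every transient random walk on $\Z$? Find a necessary and sufficient condition on $\Z$ that holds without (R).
\end{problem}

\appendix
\section{Equivalent forms of the test}
\label{sec:appendix}

This appendix proves Lemma~\ref{lem:equiv}, using only Section~\ref{sec:capacity}, and then deduces Corollary~\ref{cor:examples}. We begin with two facts about series.

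\begin{lemma}
\label{lem:series}
\textup{(a)} If $x_j > 0$ is non-decreasing and $\sum_j 1/x_j = \infty$, then $\sum_j 1/(j + x_j) = \infty$.

\textup{(b)} Let $b$ and $b'$ be non-increasing with limit $0$. Suppose that, for some positive integer $M$, we have $b'_{Mk} \leq M (b_k + 1/k)$ for all large $k$. If $b$ is rapid, then so is $b'$.
\end{lemma}

\begin{proof}
Part (a) is clear if $x_j \geq j$ for all large $j$. Otherwise $x_J \leq J$ for infinitely many $J$, and for each such $J$ the terms with $J/2 \leq j \leq J$ sum to at least $1/4$. For (b), choose an integer $a$ with $2^a \geq 2M$. Then $k_j(b') \leq M \max \{ k_{j+a}(b), 2^{j+a} \}$ for all large $j$, and (a) applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:equiv}]
By the Markov property, $\Pr(\lambda = n) = \Pr(S_n = 0)/G(0,0)$. Choose $n_0 \geq 1$ with $\Pr(S_{n_0} = 0) > 0$. Then $\Pr(\lambda = n + n_0) \geq \Pr(S_{n_0} = 0) \Pr(\lambda = n)$, so $\lambda$ is unbounded and $p_n := \Pr(\lambda = n \mid \lambda \geq n)$ is bounded away from $1$. For $x > 0$, let $N(x) := \min \{ n : \Pr(\lambda > n) \leq 2^{-x} \}$. The set $\{ x : N(x) = n \}$ is an interval of length $-\log_2 (1 - p_n) \asymp p_n$. Hence $\Sigma = \infty$ if and only if $\int^\infty \ud x / \log \log N(x) = \infty$. The function $N$ is non-decreasing, and the sequence in (ii) has $k_j = \log_2 N(j) + O(1)$. Thus (i) and (ii) are equivalent.

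The remaining equivalences follow from Lemma~\ref{lem:series}(b), as we now check. By Lemma~\ref{lem:scales}, $t_k \leq \bt_k \leq C (t_k + 1/k)$, so (iii) and (iv) are equivalent. Taking $x = y = 0$ in~\eqref{eq:oscillation} gives
\[ \bigl| G(0,0) \, \Exp [ 1 - q_k^\lambda ] - t_k \bigr| \leq C g_k . \]
Also $\Exp [ 1 - q_k^\lambda ] \geq c \, \Pr(\lambda \geq 2^k)$ and $\Exp [ 1 - q_{2k}^\lambda ] \leq \Pr(\lambda \geq 2^k) + 2^{-k}$. Therefore
\begin{equation}
\label{eq:lambda-t}
\Pr(\lambda \geq 2^k) \leq C \bt_k, \qquad t_{2k} \leq C \bigl( \Pr(\lambda \geq 2^k) + 1/k \bigr) ,
\end{equation}
so (iv) implies (ii), and (ii) implies (iii).

Finally, let $d \geq 2$ and let $b$ be the sequence in (v). Splitting the integral according to whether $\theta \in E_k$, and using~\eqref{eq:shell}, gives $b_k \leq \bt_k + C 2^{-k}$. Conversely, $\Re \psi(\theta) \geq c \|\theta\|^2$ under (W), by~\cite[P7.5]{spitzer}. Hence $E_{3k} \subseteq \{ \|\theta\| \leq 2^{-k} \}$ and $t_{3k} \leq b_k$ for large $k$. So (iv) implies (v), and (v) implies (iii).
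\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Here $\psi(\theta) = \sum_x \Pr(Z = x) (1 - \cos (\theta \cdot x))$. Split the sum at $\|x\| = 1/\|\theta\|$, and note that $1 - \cos (\theta \cdot x) \asymp (\theta \cdot x)^2$ in the inner part. Karamata's theorem then gives
\[ \psi(\theta) \asymp \|\theta\|^d \log (1/\|\theta\|) \, \omega \bigl( \log (1/\|\theta\|) \bigr), \text{ as } \theta \to 0 . \]
Hence $g_k \asymp v_k \asymp 1/(k \omega(k))$, and (R) holds. By the Chung--Fuchs criterion~\cite[\S 8]{spitzer}, a symmetric walk is transient if and only if $\int 1/\psi < \infty$, that is, $\sum_k v_k < \infty$. In that case (W) holds and $\bt_k \asymp b_k$. The result follows from Theorem~\ref{thm:main} and Lemmas~\ref{lem:equiv} and~\ref{lem:series}(b).
\end{proof}

\end{document}
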